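\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title{Roth's theorem with exponent $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a subset of $\{1,\dots,N\}$ with no non-trivial three-term
arithmetic progression has size at most
$N\exp\big(-c(\log N)^{1/4}(\log\log N)^{-1/2}\big)$.
The best previous exponent of $\log N$ was $1/6$, due to Raghavan. The main new
tool is an almost-periodicity theorem for sets that are extremal in a
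hypercontractive inequality, proved by an entropy argument. The same tool shows
that if $A\subseteq\F_2^n$ has density $\alpha$, then $A+A+A+A$ contains a
subspace of codimension $(\log(1/\alpha))^{2+o(1)}$.
\end{abstract}

\section{Introduction}

Call a set $A$ \emph{progression-free} if $x+y=2z$ with $x,y,z\in A$ forces
$x=y=z$. Let $r_3(N)$ be the largest size of a progression-free subset of
$\{1,\dots,N\}$. Roth \cite{Roth} proved that $r_3(N)\ll N/\log\log N$. After
work of Heath-Brown, Szemer\'edi, Bourgain, Sanders and Bloom, Schoen
\cite{Schoen} obtained $r_3(N)\ll N(\log\log N)^{3+o(1)}/\log N$, and Bloom and
Sisask \cite{BSlog} obtained $r_3(N)\ll N/(\log N)^{1+c}$. Kelley and Meka
\cite{KM} then proved
\[
 r_3(N)\le N\exp\big(-c(\log N)^{1/12}\big),
\]
and Bloom and Sisask \cite{BS9} raised the exponent to $1/9$. The best bound
known to us (see also \cite{ER}) is that of Raghavan \cite{Rag}:
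\[
 r_3(N)\le N\exp\big(-c(\log N)^{1/6}(\log\log N)^{-1/6}\big).
\]
In the other direction, Behrend \cite{Beh} showed that
$r_3(N)\ge N\exp(-C(\log N)^{1/2})$. The constant $C$ was improved in
\cite{EHPS}. We raise the exponent in the upper bound from $1/6$ to $1/4$.

\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $N$,
\[
 r_3(N)\le N\exp\left(-c\,\frac{(\log N)^{1/4}}{(\log\log N)^{1/2}}\right).
\]
The same bound holds for progression-free subsets of any abelian group of odd
order $N$.
\end{theorem}

The method also improves Bogolyubov's lemma in vector spaces.

\begin{theorem}\label{t:bog}
Let $r$ be a prime, let $A\subseteq\F_r^n$ have density $\alpha>0$, and put
$L=2+\log(1/\alpha)$. Then $2A-2A$ contains a subspace of codimension
$O(L^2(\log L)^2)$, with an absolute implied constant.
\end{theorem}

Sanders \cite{San} obtained codimension $O(L^4)$. This was recently improved to
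$O(L^3)$ by Fei \cite{Fei} and by Hosseini, Kelley and Lovett \cite{HKL}. In
$\F_2^n$, codimension $O(L^2)$ is known with eight summands \cite{HKL} or twelve
summands \cite{PRS} in place of four.

\subsection*{The argument}

Let $A$ be progression-free with density $e^{-L}$ in a Bohr set, and let
$f=e^L1_A$. The first steps of the Kelley--Meka argument give a set $U$, of
density $e^{-O(L^2)}$ in a smaller Bohr set, such that $f*\mu_U$ has large $L^2$
norm. One has to replace $U$ by a Bohr set. In \cite{Rag} this adds $O(L^4)$ to
the rank and increases the density by a constant factor. We add
$O(\lambda L^2\log L)$ to the rank and increase the density by a factor
$e^\lambda$, for some $\lambda\gg1$. There are two new steps.

\begin{enumerate}
\item We take $q\asymp L^2$ and choose $U$ to maximise
$\|f*\mu_U\|_2^2\,|U|^{2/q}$. In the method of Croot and Sisask \cite{CS},
almost-periods come from random samples of $U$, and every sample is charged the
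same loss in the density of the set of almost-periods. We show that, if $U$ is
extremal and $\|f\|_\infty\le e^\ell$, then the $k$th sample costs only
$O(q\ell/k+\log q)$ in entropy. So $2q$ samples cost $O(q\ell\log q)$ in total
(Proposition~\ref{p:ap}).
\item This gives a Bohr set $B'$, of additional rank $O(q\ell\log q)$, such that
replacing $f$ by $f*\mu_{B'}$ hardly decreases the maximum. If
$\|f*\mu_{B'}\|_\infty\ge e^{\ell/2}$, the gain in density is proportional to the
cost in rank. Otherwise we repeat with $f*\mu_{B'}$ in place of $f$, and $\ell$
is halved. Only the last Bohr set in this process is kept
(Proposition~\ref{p:inc}).
\end{enumerate}
The density increment argument then ends with rank $O(L^3\log L)$ and radius
$\exp(-O(L\log L))$. This gives $\log N\ll L^4(\log L)^2$.

Several ingredients come from earlier work. Sifting, and the use of positivity of
odd moments, are due to Kelley and Meka \cite{KM}; see also \cite{BSexp}. The idea
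of passing to a set $U$ which further sifting cannot much improve is due to
Raghavan \cite{Rag}, who also showed that the radius need not lose a power of the
density at each step. The resampling form of the Croot--Sisask argument that we
use appears in Fei's paper \cite{Fei}. Lemma~\ref{l:chang} is Sanders's local form
\cite{San} of Chang's lemma \cite{Chang}. We prove everything we need, apart from
textbook facts about entropy and Bohr sets.

\section{Preliminaries}

Throughout, $G$ is a finite abelian group, logarithms are natural, and all implied
constants are absolute. ``Large'' means larger than a suitable absolute constant.
Convolutions, Fourier transforms and the norms $\|\cdot\|_1$, $\|\cdot\|_2$ of
functions on $G$ use counting measure. For non-empty $X\subseteq G$ let
$\mu_X=1_X/|X|$. For a function $\Phi$ on $G$ and non-empty $Y,Y'\subseteq G$ put
\[
 \|\Phi\|_{p;Y,Y'}=\big(\E_{a\in Y,\,b\in Y'}|\Phi(a-b)|^p\big)^{1/p}.
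\]
We write $t_+=\max(t,0)$ and $t_-=\max(-t,0)$. We shall use the inequality
$\log(1+t)\ge t-t^2$, valid for $t\ge-1/2$.

\subsection*{Inner products}

\begin{lemma}\label{l:gram}
Let $(u_a)$ and $(v_b)$ be finite families in a real inner product space, and let
$p\ge1$ be an integer. Then
\[
 \big|\E_{a,b}\ip{u_a}{v_b}^p\big|^2\le
 \E_{a,a'}\ip{u_a}{u_{a'}}^p\cdot\E_{b,b'}\ip{v_b}{v_{b'}}^p .
\]
If $p$ is odd, then $R(a,a')=\ip{u_a}{u_{a'}}$ satisfies $\E R_-^p\le\E R_+^p$.
\end{lemma}

\begin{proof}
We have $\E_{a,b}\ip{u_a}{v_b}^p=\ip{\E_au_a^{\otimes p}}{\E_bv_b^{\otimes p}}$,
so the first claim is the Cauchy--Schwarz inequality. The second follows from
$\E R^p=\|\E_au_a^{\otimes p}\|^2\ge0$.
\end{proof}

\subsection*{Entropy}

We write $H$ for Shannon entropy and $I$ for mutual information. Besides the chain
rule and the fact that conditioning does not increase entropy, we use the
following standard facts about finitely supported random variables. The first two
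are instances of Jensen's inequality.
\begin{itemize}
\item[(E1)] If $z$ takes values in $\Omega$ and $w>0$, then
$H(z)+\E\log w(z)\le\log\sum_{a\in\Omega}w(a)$.
\item[(E2)] If $\Phi>0$ and $\tilde b$ is a copy of $b$ independent of $z$, then
$\E\log\Phi(z,b)\le I(z;b)+\log\E\Phi(z,\tilde b)$.
\item[(E3)] If $b_1,\dots,b_k$ are independent, then
$\sum_iI(z;b_i)\le I(z;b_1,\dots,b_k)$.
\end{itemize}

\subsection*{Bohr sets}

For a non-empty set $\Gamma$ of characters of $G$ and $\rho>0$, the Bohr set of
\emph{rank} $d=|\Gamma|$ and \emph{radius} $\rho$ is
\[
 B=B(\Gamma,\rho)=\{x\in G:|\arg\gamma(x)|\le2\pi\rho\text{ for all }\gamma\in\Gamma\},
\]
where $\arg$ takes values in $(-\pi,\pi]$. Its dilates are $B_t=B(\Gamma,t\rho)$.
Thus $B=-B$ and $B_s+B_t\subseteq B_{s+t}$. We call $B$ \emph{regular} if
$\rho\le1$ and
\[
 |B_{1+\kappa}|\le(1+100d\kappa)|B|\qquad\text{for }0\le\kappa\le1/(100d).
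\]
We use two standard facts (see \cite{Bour} and \cite[Section 4.4]{TV}). If
$\rho\le1$, then $|B|\ge\rho^d|G|$, and $B_t$ is regular for some $t\in[1/2,1]$.
It follows directly from the definition that a regular $B$ satisfies
\begin{equation}\label{e:shift}
 \|\mu_{B+x}-\mu_B\|_1\le200d\kappa\qquad\text{for }x\in B_\kappa,\quad\kappa\le1/(100d).
\end{equation}

\begin{lemma}[Local Chang lemma]\label{l:chang}
Let $T$ be a regular Bohr set of rank $d$ and radius $\rho$. Let $D\ge1$ and
$0<\theta\le1$, and let $X\subseteq T$ satisfy $|X|\ge e^{-D}|T|$. Put
$\Delta=\{\gamma:|\widehat{\mu_X}(\gamma)|\ge1/2\}$. Then there is a regular Bohr
set $B'$ of rank at most $d+O(D)$ and radius $\gg\theta\rho/(d^2D)$ such that
$|1-\gamma(x)|\le\theta$ for all $\gamma\in\Delta$ and $x\in B'$.
\end{lemma}

\begin{proof}
Write $T=B(\Gamma,\rho)$ and $m=\lceil40D\rceil$. Choose a regular dilate
$T'=T_\delta$ with $1/(200dm)\le\delta\le1/(100dm)$, and let $T^+=T_{1+1/(100d)}$.
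The probability measure $\sigma=\mu_{T^+}*\mu_{T'}^{*m}$ equals
$1/|T^+|\ge1/(2|T|)$ on $T$. Hence $\mu_X\le2e^D\sigma$.

Let $\Delta_0=\{\gamma:|\widehat{\mu_{T'}}(\gamma)|\ge1/2\}$. Call a sequence
$\gamma_1,\dots,\gamma_j$ in $\Delta$ \emph{independent} if
$\prod_i\gamma_i^{e_i}\notin\Delta_0$ for every non-zero $e\in\{-1,0,1\}^j$.
Suppose that there is an independent sequence of length $m$. Choose $\omega_i$ of
modulus $1$ with $\E_{x\in X}\re(\omega_i\gamma_i(x))\ge1/2$, and put
$\Pi=\prod_{i\le m}\big(1+\frac14\re(\omega_i\gamma_i)\big)$. Since
$|\widehat\sigma|\le2^{-m}$ outside $\Delta_0$, expanding the product gives
$\sum_x\Pi(x)\sigma(x)\le1+(5/4)^m2^{-m}\le2$. By Jensen's inequality,
\[
 e^{m(1/8-1/16)}\le\exp\big(\E_{x\in X}\log\Pi(x)\big)\le\E_{x\in X}\Pi(x)\le4e^D.
\]
This contradicts $m\ge40D$.

So there is a maximal independent sequence $\gamma_1,\dots,\gamma_j$, and $j<m$.
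By maximality, every $\gamma\in\Delta$ has the form
$\gamma_0\prod_{i\le j}\gamma_i^{e_i}$ with $\gamma_0\in\Delta_0$ and
$e_i\in\{-1,0,1\}$. Let $\kappa=\theta/(800d)$ and
$B''=B(\Gamma\cup\{\gamma_1,\dots,\gamma_j\},\kappa\delta\rho)\subseteq T'_\kappa$.
For $x\in B''$, \eqref{e:shift} gives
$\frac12|1-\gamma_0(x)|\le\|\mu_{T'+x}-\mu_{T'}\|_1\le\theta/4$. Therefore
$|1-\gamma(x)|\le\theta/2+2\pi m\kappa\delta\rho\le\theta$. Take for $B'$ a regular
dilate $B''_t$ with $t\in[1/2,1]$.
\end{proof}

\section{A sifting inequality}

For a function $f:G\to[0,\infty)$ that is not identically zero, and non-empty
$V\subseteq G$, define
\[
 g_f(x)=\frac1{\|f\|_1}\sum_sf(s)f(s+x),\qquad
 Q_f(V)=\frac{\|f*\mu_V\|_2^2}{\|f\|_1}.
\]
We drop the subscript when $f$ is fixed. Writing $\int ds$ for
$\|f\|_1^{-1}\sum_{s\in G}$, we have
\begin{equation}\label{e:gram}
 g(a-b)=\int f(s-a)f(s-b)\,ds .
\end{equation}
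Thus $g(a-b)$ is a non-negative inner product, and Lemma~\ref{l:gram} applies to
it. For every probability measure $\mu$ on $G$,
\begin{equation}\label{e:energy}
 \sum_{a,b}\mu(a)\mu(b)g(a-b)=\frac{\|f*\mu\|_2^2}{\|f\|_1}\le\|f\|_\infty .
\end{equation}
In particular $Q(V)=\E_{a,b\in V}\,g(a-b)\le\|f\|_\infty$.

\begin{lemma}\label{l:sift}
Let $q\ge2$, $\ell\ge0$, $\Lambda\ge1$ and $\|f\|_\infty\le e^\ell$. Let
$Y\subseteq G$ be non-empty, and suppose that
\[
 Q(V)\le\Lambda\,(|Y|/|V|)^{2/q}\qquad\text{for all non-empty }V\subseteq Y.
\]
Then $\|g\|_{p;Y,Y}\le\Lambda e^{(p-1)\ell/q}$ for every integer $p\ge1$.
\end{lemma}

\begin{proof}
For $\phi:Y\to\mathbb R$ define the seminorm
\[
 \mathcal N(\phi)=\Big(\int\big(\E_{a\in Y}\phi(a)f(s-a)\big)^2ds\Big)^{1/2}.
\]
The hypothesis says that $\mathcal N(1_V)\le\Lambda^{1/2}(\E_Y1_V)^{1-1/q}$. If
$0\le\phi\le M$, write $\phi=M\int_0^11_{\{\phi>Mt\}}\,dt$. The triangle inequality
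and concavity give
\begin{equation}\label{e:layer}
 \mathcal N(\phi)\le\Lambda^{1/2}M^{1/q}(\E_Y\phi)^{1-1/q}.
\end{equation}
For $j\ge0$ and $\mathbf s\in G^j$ let $\phi_{\mathbf s}(a)=\prod_{i\le j}f(s_i-a)$,
so that $0\le\phi_{\mathbf s}\le e^{j\ell}$. Put $m_j=\E_{a,b\in Y}\,g(a-b)^j$. By
\eqref{e:gram},
\[
 \int\E_Y\phi_{\mathbf s}\,d\mathbf s=1,\qquad
 \int(\E_Y\phi_{\mathbf s})^2d\mathbf s=m_j,\qquad
 \int\mathcal N(\phi_{\mathbf s})^2d\mathbf s=m_{j+1}.
\]
So \eqref{e:layer} and H\"older's inequality give
\[
 m_{j+1}\le\Lambda e^{2j\ell/q}\int(\E_Y\phi_{\mathbf s})^{2-2/q}d\mathbf s
 \le\Lambda e^{2j\ell/q}\,m_j^{1-2/q}.
\]
Since $m_0=1$ and $\Lambda\ge1$, induction gives $m_j\le\Lambda^je^{j(j-1)\ell/q}$.
\end{proof}

\section{Almost-periodicity for extremal sets}

The following proposition is the main step of the paper.

\begin{proposition}\label{p:ap}
Let $q$ be a large integer and let $1\le\ell\le10^{-5}q/\log q$. Let
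$f:G\to[0,e^\ell]$ be not identically zero. Let $U,T\subseteq G$ be non-empty, and
put $\Omega=U+T-T$ and $K=Q(U)$. Suppose that
\begin{itemize}
\item[(a)] $Q(V)|V|^{2/q}\le K|U|^{2/q}$ for all non-empty $V\subseteq U$;
\item[(b)] $Q(V)|V|^{2/q}\le e^{1/q}K|U|^{2/q}$ for all non-empty $V\subseteq\Omega$;
\item[(c)] $K|U|^{2/q}\ge|\Omega|^{2/q}$.
\end{itemize}
Then there is $X\subseteq T$ with $|X|\ge\exp(-O(q\ell\log q))\,|T|$ and
\[
 \|f*\mu_U*\mu_X\|_2^2\ge\Big(1-O\Big(\frac{\ell+\log q}{q}\Big)\Big)\|f*\mu_U\|_2^2 .
\]
\end{proposition}

\begin{proof}
Put
\[
 \eta=\ell/q,\qquad Z=g/K,\qquad\tau=e^{-\ell}/q,\qquad\Psi=Z+\tau .
\]
Note that $U\subseteq\Omega$. Since $K\le e^\ell$, hypothesis (c) gives
\begin{equation}\label{e:Omega}
 (|\Omega|/|U|)^{1/q}\le e^{\ell/2}.
\end{equation}

\medskip\noindent\emph{Step 1: upper bounds for moments.}
Let $Y\subseteq\Omega$ be non-empty and let $p\ge1$ be an integer. By (b),
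Lemma~\ref{l:sift} applies with $\Lambda=e^{1/q}K(|U|/|Y|)^{2/q}$, which is at
least $1$ by (c). It gives $\|Z\|_{p;Y,Y}\le e^{p\eta}(|U|/|Y|)^{2/q}$. We use this
for both $Y$ and $U$, and apply Lemma~\ref{l:gram}, to obtain
\begin{equation}\label{e:mom}
 \|Z\|_{p;Y,U}\le e^{p\eta}(|U|/|Y|)^{1/q}.
\end{equation}
By \eqref{e:Omega} we have $\tau\le\eta(|U|/|Y|)^{1/q}$, and so
$\|\Psi\|_{p;Y,U}\le e^{2p\eta}(|U|/|Y|)^{1/q}$. Define
\[
 w_p(a)=\big(\E_{b\in U}\Psi(a-b)^p\big)^{1/p}>0.
\]
List $\Omega$ as $a_1,a_2,\dots$ in decreasing order of $w_p$. Taking
$Y=\{a_1,\dots,a_i\}$ shows that $w_p(a_i)\le e^{2p\eta}(|U|/i)^{1/q}$. Since
$\sum_{i\le n}i^{-1+1/q}\le qn^{1/q}$, we conclude from \eqref{e:Omega} that
\begin{equation}\label{e:sum}
 \sum_{a\in\Omega}w_p(a)^{q-1}\le e^{2p\ell}|U|^{1-1/q}\,q|\Omega|^{1/q}
 \le q\,e^{3p\ell}|U| .
\end{equation}

\medskip\noindent\emph{Step 2: a lower bound for the logarithmic mean.}
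We claim that
\begin{equation}\label{e:log}
 \E_{a,b\in U}\log\Psi(a-b)\ge-6\eta .
\end{equation}
In this step $a,b$ are independent and uniform on $U$, and $Z$ stands for
$Z(a-b)$. We have $\E Z=1$. By \eqref{e:mom}, $\E(Z-1)^2\le e^{4\eta}-1\le5\eta$.
It remains to control the event $Z\le1/2$.

Let $F(a)=\E_{b\in U}Z(a-b)$. We first show that $F\ge1-1/q$ on $U$. This is clear
if $|U|=1$. Otherwise fix $a\in U$ and let $V=U\setminus\{a\}$. By
Lemma~\ref{l:gram}, hypothesis (a) and the weighted AM--GM inequality,
\[
 |U|-F(a)=\sum_{v\in V}F(v)\le|V|\Big(\frac{Q(V)}K\Big)^{1/2}
 \le|V|^{1-1/q}|U|^{1/q}\le|U|-1+\frac1q ,
\]
as required.

By \eqref{e:gram} we can write $Z(a-b)=\ip{v_a}{v_b}$. Then
$\bar v=\E_{a\in U}v_a$ is a unit vector and $F(a)=\ip{v_a}{\bar v}$. Hence
\[
 R(a,b):=\ip{v_a-F(a)\bar v}{v_b-F(b)\bar v}=Z(a-b)-F(a)F(b)\le Z-1+2/q .
\]
Let $m$ be an odd integer in $[2\log q,3\log q]$. Bernoulli's inequality gives
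$100(Z-1)_+\le Z^{100}$. So, by \eqref{e:mom} with $Y=U$ and $p=100m$,
\[
 (\E R_+^m)^{1/m}\le\frac1{100}e^{10^4m\eta}+\frac2q
 \le\frac{e^{0.3}}{100}+\frac2q\le0.02 .
\]
If $Z\le1/2$ then $R\le-0.4$. By the second part of Lemma~\ref{l:gram},
\[
 \PP(Z\le1/2)\le0.4^{-m}\,\E R_-^m\le0.4^{-m}\,\E R_+^m\le20^{-m}\le q^{-2}.
\]
Finally, we have the pointwise bound
\[
 \log(Z+\tau)\ge(Z-1)-(Z-1)^2-\log(1/\tau)\,1_{\{Z\le1/2\}} .
\]
Taking expectations proves \eqref{e:log}, because $(\ell+\log q)q^{-2}\le\eta$.

\medskip\noindent\emph{Step 3: the cost of one more sample.}
Fix an integer $k$ with $1\le k\le2q$. Let $x$ be uniform on $T$ and let
$b_0,b_1,\dots,b_k$ be uniform on $U$, all independent. Put $y_i=x+b_i$ and
$\mathbf y=(y_1,\dots,y_k)$. Given $\mathbf y$, the variable $x$ is uniform on
\[
 X(\mathbf y)=T\cap(y_1-U)\cap\dots\cap(y_k-U).
\]
Given all these variables, choose $x'$ uniformly from $X(\mathbf y)$. Set
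\[
 b_i'=y_i-x'\quad(1\le i\le k),\qquad z=b_0+x-x',\qquad\delta_k=H(z)-\log|U| .
\]
The construction has the following properties.
\begin{itemize}
\item The pair $(x',\mathbf y)$ has the same law as $(x,\mathbf y)$. So
$b_1',\dots,b_k'$ are independent and uniform on $U$.
\item The variable $b_0$ is independent of $(x,x',\mathbf y)$. Given $\mathbf y$,
the variables $x,x',b_0$ are independent.
\item We have $z\in\Omega$, and $z-b_i'=b_0-b_i$ for $1\le i\le k$.
\end{itemize}
Since $H(z\mid b_1',\dots,b_k')\ge H(z\mid x,x',\mathbf y)=\log|U|$, we have
$0\le I(z;b_1',\dots,b_k')\le\delta_k$. By (E3) there is an $i$ with
$I(z;b_i')\le\delta_k/k$.

Let $p=\lceil2q/k\rceil$. Apply (E2) to the pair $(z,b_i')$ and the function
$\Phi(a,b)=\Psi(a-b)^p/w_p(a)^p$, which has mean $1$ over $b\in U$ for each $a$.
This gives
\[
 p\,\E\log\Psi(b_0-b_i)-p\,\E\log w_p(z)\le\delta_k/k .
\]
By \eqref{e:log},
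\begin{equation}\label{e:wlow}
 -\E\log w_p(z)\le6\eta+\frac{\delta_k}{pk}\le6\eta+\frac{\delta_k}{2q}.
\end{equation}
On the other hand, (E1) and \eqref{e:sum} give
\[
 \delta_k\le3p\ell+\log q-(q-1)\,\E\log w_p(z).
\]
Together these imply $\delta_k\le3p\ell+\log q+6\ell+\delta_k/2$. As $p\le4q/k$, we
obtain
\begin{equation}\label{e:delta}
 \delta_k\le18p\ell+2\log q\le\frac{72q\ell}k+2\log q .
\end{equation}
The quantity $\delta_k$ bounds the information about $x$ carried by one more
sample. Indeed, by conditional independence,
\begin{equation}\label{e:next}
 I(x;x+b_0\mid\mathbf y)=H(x+b_0\mid\mathbf y)-\log|U|
 =H(z\mid\mathbf y,x')-\log|U|\le\delta_k .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Now take $k=2q$. We have $I(x;y_1)\le\log(|U+T|/|U|)\le q\ell/2$ by
\eqref{e:Omega}. The chain rule, with \eqref{e:delta} and \eqref{e:next} for each
smaller value of $k$, gives
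\begin{equation}\label{e:size}
 \E\log\frac{|T|}{|X(\mathbf y)|}=I(x;y_1,\dots,y_{2q})
 \le\frac{q\ell}2+\sum_{j=1}^{2q-1}\delta_j\ll q\ell\log q .
\end{equation}
For $k=2q$ we have $p=1$, so \eqref{e:wlow} and \eqref{e:delta} give
\[
 \E w_1(z)\ge1+\E\log w_1(z)\ge1-O\big((\ell+\log q)/q\big).
\]
Let $b$ be uniform on $U$ and independent of everything else. Then
\[
 \E w_1(z)=\tau+\E Z\big((b_0+x)-(b+x')\big).
\]
Given $\mathbf y$, the variables $b_0+x$ and $b+x'$ are independent, each with law
$\mu_U*\mu_{X(\mathbf y)}$. So \eqref{e:energy} and $\tau\le1/q$ give
\begin{equation}\label{e:loss}
 \E\left(1-\frac{\|f*\mu_U*\mu_{X(\mathbf y)}\|_2^2}{\|f*\mu_U\|_2^2}\right)
 \ll\frac{\ell+\log q}q .
\end{equation}
The random variables averaged on the left of \eqref{e:size} and \eqref{e:loss} are
non-negative. By Markov's inequality, there is a value of $\mathbf y$ for which
each is at most three times its mean. Take $X=X(\mathbf y)$.
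\end{proof}

\section{A density increment proportional to its cost}

\begin{proposition}\label{p:inc}
Let $q$ be a large integer and $p$ a positive integer. Suppose that
$1\le L\le10^{-5}q/\log q$ and $pL\le q/100$. Let $P$ be a regular Bohr set of
rank $d$ and radius $\rho$. Let $f:G\to[0,e^L]$ be not identically zero, and
suppose that
\[
 \|g_f\|_{p;P,P}\ge8/5 .
\]
Then there are $\lambda\ge1/6$ and a regular Bohr set $B'$, of rank at most
$d+O(\lambda q\log q)$ and radius at least $\rho(dq)^{-8}$, such that
$\|f*\mu_{B'}\|_\infty\ge e^\lambda$.
\end{proposition}

\begin{proof}
For a non-zero function $h:G\to[0,\infty)$ and $1\le t\le1+1/(100d)$, put
\[
 \Lambda(h,t)=\max_{\emptyset\ne V\subseteq P_t}Q_h(V)\Big(\frac{|V|}{2|P|}\Big)^{2/q}.
\]
This is non-decreasing in $t$. Regularity gives $|P_t|\le2|P|$, so
\begin{equation}\label{e:Lsup}
 \Lambda(h,t)\le\|h\|_\infty .
\end{equation}
Lemma~\ref{l:sift} with $Y=P$ gives
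$8/5\le e^{1/100}\max\big(1,2^{2/q}\Lambda(f,1)\big)$. Hence $\Lambda(f,1)\ge3/2$.
Put $t_j=1+j/(100dq)$ for $0\le j\le q$.

\medskip\noindent\textbf{Claim.}
\emph{Let $0\le j<q$ and $1\le\ell\le L$. Suppose that $\|h\|_\infty\le e^\ell$ and
$\Lambda(h,t_j)\ge1$. Then there is a regular Bohr set $B'$, of rank at most
$d+O(q\ell\log q)$ and radius at least $\rho(dq)^{-8}$, such that}
\[
 \Lambda(h*\mu_{B'},t_{j+1})\ge\Big(1-O\Big(\frac{\ell+\log q}q\Big)\Big)\Lambda(h,t_j).
\]

To prove this, let $\kappa=1/(100dq^3)$, so that $t_{j+1}=t_j+q^2\kappa$. On
$[t_j,t_{j+1}]$ we have $1\le\Lambda(h,\cdot)\le e^\ell\le e^q$. So there is
$t=t_j+i\kappa$, with $0\le i<q^2$, such that
\[
 \Lambda(h,t+\kappa)\le e^{1/q}\Lambda(h,t).
\]
Let $U\subseteq P_t$ attain the maximum defining $\Lambda(h,t)$. Let
$T=P_{\kappa'}$ be regular, with $\kappa/4\le\kappa'\le\kappa/2$. Then
$\Omega=U+T-T\subseteq P_{t+\kappa}$. We apply Proposition~\ref{p:ap} to $h$.
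Hypothesis (a) holds by the choice of $U$, and (b) by the choice of $t$. Hypothesis
(c) holds because $\Lambda(h,t)\ge1$ and $|\Omega|\le2|P|$. We obtain
$X\subseteq T$ such that, with $\psi=h*\mu_U$,
\[
 |X|\ge e^{-D}|T|,\qquad\|\psi*\mu_X\|_2^2\ge(1-\eps)\|\psi\|_2^2,
\]
where $1\le D\ll q\ell\log q\le q^2$ and $\eps\ll(\ell+\log q)/q$.

Let $\Delta=\{\gamma:|\widehat{\mu_X}(\gamma)|\ge1/2\}$. By Parseval's identity,
$\frac34\sum_{\gamma\notin\Delta}|\widehat\psi(\gamma)|^2\le\eps\sum_\gamma|\widehat\psi(\gamma)|^2$.
Lemma~\ref{l:chang} with $\theta=1/q$ gives a regular Bohr set $B'$ with
$|\widehat{\mu_{B'}}|\ge1-1/q$ on $\Delta$. Its rank is at most $d+O(D)$. Its radius
is $\gg\rho d^{-3}q^{-6}$, and hence is at least $\rho(dq)^{-8}$. By Parseval's
identity again,
\[
 \|\psi*\mu_{B'}\|_2^2\ge(1-1/q)^2(1-4\eps/3)\|\psi\|_2^2 .
\]
As $\|h*\mu_{B'}\|_1=\|h\|_1$, this says that
$Q_{h*\mu_{B'}}(U)\ge(1-1/q)^2(1-4\eps/3)Q_h(U)$. Since $U\subseteq P_{t_{j+1}}$ and
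$\Lambda(h,t)\ge\Lambda(h,t_j)$, the Claim follows.

\medskip
We now iterate, starting from $f_0=f$. Given $f_j$, put $\ell_j=\log\|f_j\|_\infty$
and apply the Claim with $h=f_j$ and $\ell=\max(1,\ell_j)$. Call the resulting Bohr
set $B^{(j)}$, and put $f_{j+1}=f_j*\mu_{B^{(j)}}$. Stop if
$\ell_{j+1}\ge\ell_j/2$, and otherwise continue.

Let $J=\lceil\log_2q\rceil<q$. Until the process stops we have $\ell_j\le2^{-j}L$.
So the relative losses in the first $J$ applications of the Claim sum to
\[
 O\Big(\frac{L+J\log q}q\Big)=O\Big(\frac1{\log q}\Big).
\]
Since $q$ is large, it follows by induction that $\Lambda(f_j,t_j)\ge6/5$ for every
$j\le J$ for which $f_j$ is defined. In particular these applications of the Claim
are legitimate. Also $\ell_j\ge\log(6/5)>1/6$ for these $j$, by \eqref{e:Lsup}. As
$2^{-J}L<1/6$, the process stops at some $j<J$.

For this $j$ take $B'=B^{(j)}$ and $\lambda=\ell_{j+1}>1/6$. Then
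$\max(1,\ell_j)\le6\lambda$, so $B'$ has rank at most $d+O(\lambda q\log q)$. The
function $f_{j+1}$ is the convolution of $f*\mu_{B'}$ with a probability measure.
Therefore $\|f*\mu_{B'}\|_\infty\ge\|f_{j+1}\|_\infty=e^\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

In this section $|G|$ is odd and $A\subseteq G$ is non-empty and progression-free.
For a Bohr set $B$ let
\[
 \alpha(B)=\|1_A*\mu_B\|_\infty
\]
be the largest density of $A$ on a translate of $B$. Translating $A$ changes neither
this quantity nor the property of being progression-free.

\begin{proposition}\label{p:step}
Let $L$ be large, and let $B$ be a regular Bohr set of rank $d$ and radius $\rho$
with $\alpha(B)\ge e^{-L}$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] $\log|G|\ll L+d\log(2d/\rho)$.
\item[(ii)] There are $\lambda\gg1$ and a regular Bohr set $B'$, of rank at most
$d+O(\lambda L^2\log L)$ and radius at least $\rho(dL)^{-O(1)}$, such that
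$\alpha(B')\ge e^\lambda\alpha(B)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\alpha=\alpha(B)$, $\varphi=1_A/\alpha$, $\eps=10^{-3}$ and
$\kappa=\eps/(100d)$. Choose regular dilates $S=B_{\kappa_1}$ and $S'=S_{\kappa_2}$
with $\kappa_1,\kappa_2\in[\kappa/8,\kappa/4]$. Let $P=\{2s:s\in S'\}$. Doubling is
an automorphism of $G$, so $P$ is a regular Bohr set with the same rank and radius
as $S'$. Also $P\subseteq S'+S'\subseteq S_{\kappa/2}$.

If $|S|\le100\alpha^{-2}$, then (i) follows from $|S|\ge(\rho\kappa/8)^d|G|$. If
$\alpha(S')\ge(1+\eps)\alpha$, then (ii) holds with $B'=S'$. So we may assume that
\begin{equation}\label{e:assume}
 |S|\ge100\alpha^{-2}\qquad\text{and}\qquad\varphi*\mu_{S'}\le1+\eps .
\end{equation}

\medskip\noindent\emph{Choosing the origin.}
Let $\sigma=\mu_S*\mu_{S'}$ and $\nu=\mu_{S'}*\mu_{S'}$. These are symmetric
probability measures supported on $B_\kappa$, and $\sigma\le1/|S|$. By
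\eqref{e:assume}, both $\varphi*\sigma$ and $\varphi*\nu$ are at most $1+\eps$.

Translate $A$ so that $|A\cap B|=\alpha|B|$. Then each of these two functions has
sum at least $|B|$ over $B_{1+\kappa}$, and hence mean at least $1-\eps$ there. So
at some point their sum is at least $2-2\eps$. After translating $A$ again, we may
assume that this point is $0$. Then
\[
 \varphi*\sigma(0)\ge1-3\eps,\qquad\varphi*\nu(0)\ge1-3\eps .
\]
Put $m(a)=\varphi*\sigma(a)$. For $a\in P$, \eqref{e:shift} and \eqref{e:assume}
give $|m(a)-m(0)|\le(1+\eps)\cdot200d\kappa\le3\eps$. Hence
\begin{equation}\label{e:means}
 m(a)m(b)\ge(1-6\eps)^2\ge0.98\qquad(a,b\in P).
\end{equation}

\medskip\noindent\emph{Using the absence of progressions.}
Work in the real space $L^2(\sigma)$. For $a\in P$ let $v_a(s)=\varphi(a+s)$, which
has mean $m(a)$, and let $u_a=v_a-m(a)$. Write $\tilde v(s)=v(-s)$. The map
$v\mapsto\tilde v$ is an isometry that fixes constants. Let $a,b$ be independent and
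uniform on $P$, and put
\[
 R=\ip{u_a}{u_b}=\ip{v_a}{v_b}-m(a)m(b).
\]
The event $(a+b)/2\in A$ has probability $\alpha\,\varphi*\nu(0)\ge\alpha/2$. On
this event, since $A$ is progression-free, only $s=(b-a)/2$ can contribute to
\[
 \ip{v_a}{\tilde v_b}=\sum_s\sigma(s)\varphi(a+s)\varphi(b-s).
\]
So on this event $\ip{v_a}{\tilde v_b}\le\alpha^{-2}/|S|\le0.01$, and by
\eqref{e:means},
\[
 \ip{u_a}{\tilde u_b}=\ip{v_a}{\tilde v_b}-m(a)m(b)\le-0.97 .
\]
Let $k=2\lceil10L\rceil$. As $k$ is even, Lemma~\ref{l:gram} gives
\[
 \E R^k\ge\E\ip{u_a}{\tilde u_b}^k\ge\tfrac12e^{-L}\,0.97^k\ge0.9^k .
\]
For the odd integer $j=k+1$, the second part of the lemma gives
$\E R_+^j\ge\frac12\E|R|^j\ge\frac12\,0.9^j$. By \eqref{e:means} and the AM--GM
inequality, $\ip{v_a}{v_b}^2=(R+m(a)m(b))^2\ge3.92\,R_+$. Therefore
\begin{equation}\label{e:unbal}
 \E\ip{v_a}{v_b}^{2j}\ge\tfrac12(3.92\cdot0.9)^j\ge3^j .
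\end{equation}

\medskip\noindent\emph{The increment.}
Let $f$ equal $\varphi$ on $S+S'+P$ and $0$ elsewhere. It is not identically zero,
since $m(0)>0$. The function $f*\mu_{S'}$ is supported on $S_{1+\kappa}$ and is at
most $1+\eps$. Hence $\|f\|_1=\|f*\mu_{S'}\|_1\le(1+\eps)^2|S|$. For $a,b\in P$ we
get
\[
 0\le\ip{v_a}{v_b}\le\frac1{|S|}\sum_sf(a+s)f(b+s)\le(1+\eps)^2g_f(a-b).
\]
So \eqref{e:unbal} implies $\|g_f\|_{2j;P,P}\ge\sqrt3/(1+\eps)^2\ge8/5$.

We have $f\le e^L$ and $2j\le42L$. Since $L$ is large, Proposition~\ref{p:inc}
applies with $p=2j$ and $q=\lceil4200L^2\rceil$. The Bohr set $P$ has rank $d$ and
radius at least $\rho\kappa^2/64$, so the resulting $B'$ satisfies the rank and
radius bounds in (ii). Finally
$\alpha(B')\ge\alpha\|f*\mu_{B'}\|_\infty\ge e^\lambda\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $L=\max(L_0,\log(|G|/|A|))$, where $L_0$ is a large constant. The group $G$ is
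itself a regular Bohr set of rank $1$ and radius $1$, defined by the trivial
character. Starting from $B=G$, apply Proposition~\ref{p:step} repeatedly, and
replace $B$ by $B'$ whenever (ii) holds.

Densities are at most $1$, so the numbers $\lambda$ that occur sum to at most $L$.
In particular there are $O(L)$ steps. Every Bohr set in the sequence therefore has
rank $O(L^3\log L)$. So each step multiplies the radius by at least $L^{-O(1)}$, and
the last radius is at least $\exp(-O(L\log L))$. For the last Bohr set (i) holds,
and thus
\[
 \log|G|\ll L^4(\log L)^2 .
\]
For large $|G|$ this implies
$\log(|G|/|A|)\gg(\log|G|)^{1/4}(\log\log|G|)^{-1/2}$, which is the statement for
groups of odd order. A progression-free subset of $\{1,\dots,N\}$ remains
progression-free in $\Z/(2N+1)\Z$. This gives the bound for $r_3(N)$, after
decreasing $c$.
\end{proof}

\section{Proof of Theorem~\ref{t:bog}}

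Take $q=\lceil CL\log L\rceil$, with $C$ an absolute constant so big that $q$ is
large and $L\le10^{-5}q/\log q$. Suppose that $W$ is a subspace and that
$A'\subseteq W$ is contained in a translate of $A$ and has density
$\alpha'\ge\alpha$ in $W$. Initially $W=\F_r^n$ and $A'=A$.

If $|A'-A'|>|W|/2$, then $A'-A'$ meets each of its translates in $W$. In that case
$W\subseteq2A-2A$, and we stop.

Otherwise work in the group $W$, with $f=1_{A'}/\alpha'$. The function $g_f$ has
mean $1$ on $W$ and is supported on at most half of $W$. By H\"older's inequality,
$\|g_f\|_{4;W,W}\ge2^{3/4}>8/5$. Proposition~\ref{p:inc}, with $P=W$ and $p=4$,
gives $\lambda\ge1/6$ and a Bohr set $B'\subseteq W$ of rank $O(\lambda q\log q)$
such that $\|f*\mu_{B'}\|_\infty\ge e^\lambda$. Let $W'$ be the common kernel of the
characters defining $B'$. It has codimension $O(\lambda q\log q)$ in $W$, and $B'$
is a union of its cosets. So $A'$ has density at least $e^\lambda\alpha'$ on some
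coset of $W'$. Translate this coset to $W'$ and repeat.

The numbers $\lambda$ sum to at most $L$. So the process stops, and the total
codimension is $O(Lq\log q)=O(L^2(\log L)^2)$. \qed

\end{document}
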